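\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\dR}{{\bf R}}
\newcommand{\tY}{\tilde Y}
\newcommand{\tN}{\tilde N}
\newcommand{\tb}{\tilde\beta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}

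\begin{document}

\title{Symplectic leaves and spectral curves on Poisson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a complex projective Poisson surface, the stable sheaves
with given Chern character and given restriction to the anticanonical curve
form a connected space, so that these spaces are exactly the symplectic
leaves. On a del Pezzo surface with smooth anticanonical curve, and for a
semistable restriction, we identify the slope-stable bundles in a leaf of
any rank with an open subset of a generalized Hitchin system on an explicit
rational surface. This solves the Deligne--Simpson problem for these leaves
in terms of roots of $\mathsf E_n$, matches rigid bundles with $-2$-curves,
and reduces the Dr\'ezet--Le Potier problem on every del Pezzo surface to a
sequence of Cremona transformations.
\end{abstract}

\tableofcontents

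\section{Introduction}

When a smooth projective surface $X$ carries a Poisson structure vanishing
on a curve $C$, its moduli spaces of sheaves are Poisson, and fixing the
restriction of the sheaf to $C$ cuts out smooth symplectic subvarieties
\cite{Ty,Bo,HM,R1}. These play the role of the moduli spaces of sheaves on a
K3 surface, and they raise the same questions. Are they connected? When are
they nonempty? What are they, as symplectic varieties? A good deal is known
for sheaves of rank $0$ that meet $C$ in finitely many points. Rains
\cite{R1} moves such sheaves off the anticanonical curve by blowing up and
taking minimal lifts. The result is a generalized Hitchin system, and the
rigid sheaves come from $-2$-curves. Existence, a version of the
Deligne--Simpson problem, becomes a question about linear systems, which is
answered in \cite{R2}. In positive rank no blowup can separate a sheaf from
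$C$, and this method does not start.

We first show that the answer to the first question is always yes, for every
rank, polarization, anticanonical curve and restriction
(Theorem~\ref{thm:conn}). We then show that on a del Pezzo surface $X$ with a
smooth anticanonical curve $E$, the rank $0$ theory governs all ranks. Given
a class $v$ of positive rank and a semistable bundle $F$ on $E$, we write
down a blowup $\tY$ of $X$ and a divisor class $\tb$ on it. The slope-stable
bundles of class $v$ restricting to $F$ form a symplectic variety, and it is
the complement of finitely many theta divisors in the generalized Hitchin
system of $(\tY,\tb)$ (Theorem~\ref{thm:hitchin}). Such bundles therefore
have spectral curves, and their leaves are birational to completely
integrable systems of Jacobians.

This tells us exactly which semistable bundles on $E$ extend to slope-stable
bundles of class $v$. The class $\tb$ lies in a root lattice of type
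$\mathsf E_n$. Let $R$ be the set of positive roots that satisfy an explicit
determinant condition on $E$, and put $g(\gamma)=1+\gamma^2/2$. Then an
extension exists iff $\tb\in R$ and $g(\tb)>\sum g(\gamma_i)$ for every
nontrivial decomposition $\tb=\sum\gamma_i$ in $R$ (Theorem~\ref{thm:dsp}).
This has the same shape as Crawley-Boevey's solution of the additive
Deligne--Simpson problem \cite{CB}. For general $F$ and rank at least $2$ it
says that $\tb$ is a root. We thus obtain one criterion, valid on all del
Pezzo surfaces, for the existence of slope-stable bundles with given Chern
classes; the criteria of \cite{DLP,Ru,LZ} use inequalities indexed by
exceptional bundles. Finally, the rigid bundles correspond to $-2$-curves
(Theorem~\ref{thm:rigid}), extending \cite[Thm.~8.10]{R1} to positive rank.
Only the connectedness theorem covers unstable restrictions, singular
anticanonical curves, or other surfaces.

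The proof of connectedness adapts the argument of Mukai \cite{Mu}, in the
form given by Markman \cite{Ma} and Kaledin--Lehn--Sorger \cite{KLS}. That
argument needs a compact component, and our spaces are not compact. We use
instead the closure of a component, and remove from the $\Ext$ complex a
piece that depends only on the restriction to $C$. (Compactifications serve a
related purpose for multiplicative quiver varieties in \cite{MN}.)
Connectedness of leaves was recently proved for tame meromorphic Higgs
bundles, assuming that generic parabolic weights exist, by Lee and Lee
\cite{LL}; see \cite{MPS} for leaves in Hilbert schemes.

The spectral curves come from an embedding of the derived category of $X$ in
that of a blowup, as the orthogonal of a collection of {\em line bundles}. We
build it by lifting to surfaces Atiyah's use of the Euclidean algorithm on an
elliptic curve \cite{At,BK}, with the help of the augmentations of Hille and
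Perling \cite{HP}. The first step is the transform behind the spectral covers
of \cite{FMW}; compare also the derived equivalences of \cite{R3}. The later
steps are what let us detect the bundles that come from $X$. The
multiplicities that appear are weight expansions, as in \cite{MS}. Our
construction was also suggested by the relations between sheaves, curves and
scattering diagrams in \cite{Bou,MSi}. In a related direction, \cite{BBG}
describes the surface $X\setminus E$ itself as a moduli space of filtered
objects on $E$.

Section 2 treats connectedness. Section 3 constructs the embedding, and
Section 4 shows that it takes bundles to $1$-dimensional sheaves. In Section
5 we apply the minimal lift and identify the leaves. The last two sections
deal with existence and rigidity.

We work over $\C$. We write $D(X)$ for the bounded derived category of
coherent sheaves, and restriction to a curve always means derived
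restriction. Stability means Gieseker stability unless we say slope-stable.

\section{Connectedness of leaves}

Let $X$ be a smooth projective surface with an ample divisor, and let
$\alpha\ne0$ be a section of $\omega_X^{-1}$ with divisor $C\neq0$. Fix a
Chern character $v\in H^*(X,\mathbb Q)$ and a perfect complex $F$ on $C$. Let
$\cL(v,F)$ be the locus of stable sheaves $M$ with $\ch(M)=v$ and $M|_C\cong
F$. By \cite[Thm.~3.2]{R1} it is a locally closed, smooth, symplectic Poisson
subvariety of the moduli space. In particular
\begin{equation}\label{eq:tangent}
T_M\cL(v,F)=\im\bigl(\Ext^1(M,M\otimes\omega_X)\xrightarrow{\alpha}\Ext^1(M,M)\bigr).
\end{equation}

\begin{lem}\label{lem:family}
Let $\cL_0$ be a component of $\cL(v,F)$. There is a smooth projective
variety $Z$ with a flat family $\cM$ of semistable sheaves whose classifying
map is generically finite onto the closure of $\cL_0$.
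\end{lem}

\begin{proof}
The moduli space is a GIT quotient by a group $\SL(V)$ of a projective
subscheme of a Quot scheme. Let $W$ be the closure of the preimage of
$\cL_0$. Equivariant resolution, followed by Kirwan's blowups \cite{Ki},
gives an equivariant birational map $W'\to W$ and a linearization on $W'$ for
which the semistable locus is nonempty, equals the stable locus, and lies
over the semistable locus of $W$. Its quotient stack is a proper
Deligne--Mumford stack with projective coarse space, and it carries the
pullback of the universal sheaf. This stack has a finite cover by a scheme
\cite[Thm.~16.6]{LMB}, and we resolve a dominant component of the cover.
\end{proof}

If $K$ is a perfect complex on $Z$, a tangent vector at $z$ gives connecting
maps $H^i(K_z)\to H^{i+1}(K_z)$ on the cohomology of the fiber. They are
functorial in $K$, and they are the linear parts of the differentials of a
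minimal local model of $K$. The next lemma is a special case of
\cite[Lemma~4]{Ma}.

\begin{lem}\label{lem:chern}
Let $Z$ be smooth and projective of even dimension $n\ge2$, and let $K$ be a
perfect complex whose fibers have cohomology only in degree $1$, except at
$d$ points. Suppose that at these points the cohomology has dimensions
$1,n,1$ in degrees $0,1,2$, and that both connecting maps are nonzero for
every nonzero tangent vector. Then $c_n(-[K])=d$.
\end{lem}

\begin{proof}
Represent $K$ by vector bundles $V^0\to V^1\to V^2$, and blow up the $d$
points, with exceptional divisor $D=\sum D_i$. The hypothesis on connecting
maps shows that the saturation $\hat V^0$ of $V^0$ in $V^1$ is a subbundle
with $\hat V^0/V^0\cong\sO_D(D)$, and that the image $\hat V^2$ of $V^1$ is
locally free with $V^2/\hat V^2\cong\sO_D$. So $W=\ker(V^1\to\hat V^2)/\hat
V^0$ is a bundle of rank $n-2$, and
\[
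-[K]=[W]+[\sO(D)]+[\sO(-D)]-2[\sO].
\]
Hence $c_n(-[K])=-D^2c_{n-2}(W)$. On $D_i\cong\P^{n-1}$, with hyperplane
class $h=-D|_{D_i}$, the bundle $W$ is the cohomology of a monad
$\sO(-1)\to\sO^n\to\sO(1)$. Thus $c(W|_{D_i})=(1-h^2)^{-1}$, and each $D_i$
contributes $h\cdot h^{n-2}=1$.
\end{proof}

\begin{thm}\label{thm:conn}
If $\cL(v,F)$ is nonempty, then it is irreducible. Thus the spaces
$\cL(v,F)$ are exactly the symplectic leaves of the moduli space of stable
sheaves.
\end{thm}

\begin{proof}
Let $\cL_0$ be a component, of (even) dimension $n$, and take $Z$ and $\cM$
from Lemma~\ref{lem:family}. For $P\in\cL(v,F)$, the map $\alpha$ gives a
triangle $A_P\to B_P\to G$ of perfect complexes on $Z$, with fibers
\[
\dR\Hom(P,\cM_z\otimes\omega_X)\to\dR\Hom(P,\cM_z)\to\dR\Hom_C(F,\cM_z|_C).
\]
The point is that $G$ does not depend on $P$. Represent it by vector bundles
$G^{-1}\to G^0\to G^1\to G^2$. After a birational modification of $Z$, the
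generic image of $G^0$ extends to a subbundle $I\subset G^1$. Put
\[
G'=[G^{-1}\to G^0\to I],\qquad G''=[G^1/I\to G^2],
\]
and let $U\subset Z$ be the dense open set where $G^0\to I$ is surjective.
With $K_P=\cone(B_P\to G'')[-1]$, we have triangles
\[
K_P\to B_P\to G'',\qquad A_P\to K_P\to G'.
\]

Consider the fiber at $z$. The first triangle shows that $K_{P,z}$ has no
cohomology in negative degrees, that $H^0(K_{P,z})=\Hom(P,\cM_z)$, and that
$H^1(K_{P,z})\subset\Ext^1(P,\cM_z)$. The second shows that there is no
cohomology above degree $2$, and that $H^2(K_{P,z})$ is a quotient of
$\Ext^2(P,\cM_z\otimes\omega_X)=\Hom(\cM_z,P)^*$. Since $P$ is stable and
$\cM_z$ is semistable with the same Chern character, the cohomology is
concentrated in degree $1$ unless $\cM_z\cong P$. If $z\in U$, then
$H^1(G'_z)=0$, and so
\begin{equation}\label{eq:onU}
H^1(A_{P,z})\to H^1(K_{P,z})\ \text{is surjective},\qquad
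H^2(A_{P,z})\cong H^2(K_{P,z}).
\end{equation}

Take $P=M$, a general point of $\cL_0$. There are then $d\ge1$ points $z$
with $\cM_z\cong M$; they lie in $U$, and $Z$ is \'etale over $\cL_0$ at each
of them. By \eqref{eq:tangent} and \eqref{eq:onU}, the cohomology of
$K_{M,z}$ at such a point has dimensions $1,n,1$. A nonzero tangent vector
has a nonzero Kodaira--Spencer class $\kappa\in\Ext^1(M,M)$, and the
connecting maps of $A_M$ and $B_M$ are composition with $\kappa$. The map
$H^0(K_{M,z})\to H^1(K_{M,z})$ is nonzero, since in $B_M$ the identity goes
to $\kappa$. The map $H^1(K_{M,z})\to H^2(K_{M,z})$ is nonzero by
\eqref{eq:onU}, since by Serre duality $\kappa$ pairs nontrivially with
$\Ext^1(M,M\otimes\omega_X)$. So $-[K_M]$ has rank $n-2$, and if $n\ge2$ then
Lemma~\ref{lem:chern} gives
\begin{equation}\label{eq:cn}
c_n(-[K_M])=d\ne0.
\end{equation}

Now suppose that $N$ lies in another component. Then $N$ is not in the
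closure of $\cL_0$, so $K_N[1]$ is a vector bundle. By
Grothendieck--Riemann--Roch $\ch(B_N)=\ch(B_M)$, and thus
$\ch(K_N)=\ch(K_M)$. The bundle therefore has rank $n-2$. This is absurd if
$n=0$, and contradicts \eqref{eq:cn} if $n\ge2$.
\end{proof}

\section{The spectral transform}

From now on $X$ is a del Pezzo surface of degree $k$, polarized by $-K_X$,
and $E$ is a smooth anticanonical curve. We write a class in $K(X)$ as
$u=(r,c,\chi)$, listing its rank, first Chern class and Euler characteristic.
Its degree is $d=c\cdot E$ and its slope is $d/r$.

Fix a slope $\mu=d_0/r_0$, in lowest terms with $r_0>0$, and write
$d_0=tr_0+a$ with $0\le a<r_0$. Let $K_\mu\subset K(X)$ consist of the
classes with $(r,d)=\ell(r_0,d_0)$ for some integer $\ell=\ell(u)$. Define
weights $w_1,\dots,w_s$ as follows. Start with $(p,q)=(r_0-a,a)$. As long as
$p$ and $q$ are both positive, record $\min(p,q)$ and subtract it from the
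larger of the two (from $p$ if they are equal). If $a=0$, then $s=0$;
otherwise we end at $(p,q)=(0,1)$.

Choose a second anticanonical curve meeting $E$ in distinct points
$p_1,\dots,p_k$, and let $\tau:S\to X$ be their blowup. It has an elliptic
fibration $\rho:S\to\P^1$ with sections $e_1,\dots,e_k$, the exceptional
curves, and with fiber class $f=-K_X-\sum e_i$. Let $Y$ be the blowup of $S$
in further points $q_1,\dots,q_s$ of $E$, with exceptional classes
$\epsilon_1,\dots,\epsilon_s$. We identify $E$ with its strict transforms,
which remain anticanonical, and we omit pullbacks of divisors from the
notation. For $u\in K_\mu$, put
\begin{equation}\label{eq:beta}
\beta(u)=c+(r-d)e_1+\Bigl(r-\chi+t\ell a+r\tbinom t2\Bigr)f
-\ell\sum_{j=1}^s w_j\epsilon_j\in\Pic(Y).
\end{equation}
This is linear in $u$, and $\beta(u)\cdot f=r$.

\begin{defn}
Let $Y'$ be an iterated blowup of $X$ in points of $E$. A {\em presentation}
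on $Y'$ consists of a fully faithful Fourier--Mukai functor $\Phi:D(X)\to
D(Y')$, an autoequivalence $\Psi$ of $D(E)$ such that
$\Phi(M)|_E\cong\Psi(M|_E)$ for all $M$, and line bundles $\Lambda_j$ giving
a semiorthogonal decomposition
\[
D(Y')=\langle\Phi D(X),\Lambda_1,\dots,\Lambda_m\rangle.
\]
\end{defn}

Thus an object $N$ is in the image of $\Phi$ iff
$H^*(N\otimes\Lambda_j^{-1})=0$ for all $j$.

Let $T$ be the functor on $D(S)$ whose kernel is the ideal sheaf of the
diagonal in $S\times_{\P^1}S$, so that there is a triangle
$T(N)\to\rho^*\dR\rho_*N\to N$. It is an equivalence, as is the corresponding
functor on any Gorenstein genus one fibration whose fibers have trivial
dualizing sheaf \cite{HLS}. By base change it commutes with restriction to
$E$, where it becomes the shift by $-1$ of the spherical twist in $\sO_E$
\cite{ST}.

\begin{lem}\label{lem:start}
The functor $\Phi(M)=T(\tau^*M\otimes\sO((1-t)e_1))$ is part of a
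presentation on $S$, with $\Lambda_1=\sO(-e_1+(t-1)f)$ and
$\Lambda_i=\sO(-e_i)$ for $2\le i\le k$.
\end{lem}

\begin{proof}
By \cite{Or}, $D(S)=\langle\tau^*D(X),\sO_{e_1},\dots,\sO_{e_k}\rangle$.
Twist by $(1-t)e_1$ and apply $T$. Since $e_i$ is a section,
$T(\sO_{e_i}(j))$ is the kernel $\sO(jf-e_i)$ of $\sO(jf)\to\sO_{e_i}(j)$.
\end{proof}

\begin{lem}\label{lem:moves}
Each of the following moves turns a presentation into a presentation.
\begin{itemize}
\item[{\rm(B)}] Blow up a point of $E$, with exceptional curve $\epsilon$.
Compose $\Phi$ with pullback, keep $\Psi$, and use the line bundles
$\Lambda_1(-\epsilon),\Lambda_1,\Lambda_2(-\epsilon),\dots,\Lambda_m(-\epsilon)$.
\item[{\rm(M)}] Compose $\Phi$ with
$N\mapsto\cone(N\to\dR\Hom(N,\Lambda_1)^*\otimes\Lambda_1)[-1]$, compose
$\Psi$ with the inverse spherical twist in $\Lambda_1|_E$, and use the line
bundles $\Lambda_2,\dots,\Lambda_m,\Lambda_1\otimes\omega_{Y'}^{-1}$.
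\end{itemize}
Neither move changes an object $\Phi(M)$ whose support is disjoint from $E$.
\end{lem}

\begin{proof}
For (B), start from $\langle\Phi
D(X),\Lambda_1,\dots,\Lambda_m,\sO_\epsilon\rangle$. For a line bundle
$\Lambda$ pulled back from $Y'$, the sequence
$0\to\Lambda(-\epsilon)\to\Lambda\to\sO_\epsilon\to0$ gives
\[
\langle\Lambda,\sO_\epsilon\rangle=\langle\Lambda(-\epsilon),\Lambda\rangle
=\langle\sO_\epsilon,\Lambda(-\epsilon)\rangle .
\]
Use the last form for $\Lambda_m,\dots,\Lambda_2$ and the middle one for
$\Lambda_1$.

For (M), mutate $\Phi D(X)$ to the right through $\Lambda_1$, and then move
$\Lambda_1$ to the other end with the Serre functor. For $N\in\Phi D(X)$,
Serre duality gives $\dR\Hom(N,\Lambda_1\otimes\omega_{Y'})=0$, and so
\[
\dR\Hom(N,\Lambda_1)\cong\dR\Hom_E(N|_E,\Lambda_1|_E).
\]
Thus the mutation restricts to the inverse twist, and it fixes $N$ if
$N|_E=0$.
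\end{proof}

\begin{prop}\label{prop:transform}
There is a presentation on $Y$ with $m=k+s$ and $\Lambda_1=\sO_Y$, and with
the following properties.
\begin{itemize}
\item[{\rm(a)}] The functor $\Psi$ identifies the category of semistable
bundles of slope $\mu$ on $E$ with the category of torsion sheaves. It fixes
every class in $K(E)$ of rank and degree $0$.
\item[{\rm(b)}] For $u\in K_\mu$, we have $\Phi(u)=(0,\beta(u),0)$.
\item[{\rm(c)}] For $x\in X\setminus E$, the object $P_x=\Phi(\sO_x)[-1]$ is
a sheaf, supported on the fiber through $x$.
\end{itemize}
The coordinates of the $\Lambda_j$ in $\Pic(Y)$ do not depend on the points
$p_i$ and $q_j$.
\end{prop}

\begin{proof}
For a presentation, put $\lambda=\deg\Lambda_1|_E$ and
$b(u)=-c_1(\Phi(u)\otimes\Lambda_1^{-1})$. Define $(p,q)$ by requiring that
$\Psi$ take the rank and degree $(r_0,d_0)$ to $(q,\,q(\lambda-1)-p)$.

Begin with Lemma~\ref{lem:start}. Here $\lambda=-1$, and $(r_0,d_0)$ goes to
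$(r_0,r_0+a)$ and then to $(a,-r_0-a)$, so that $(p,q)=(r_0-a,a)$. The class
$N=\tau^*u\otimes\sO((1-t)e_1)$ has $\chi(N)=\chi-r\binom t2$, and
$\dR\rho_*N$ has rank $r+\ell a$ and degree $\chi(N)-r-\ell a$. Hence $T(N)$
has rank $\ell a$, and
\[
b(u)=c+(1-t)re_1-(\chi(N)-r-\ell a)f+\ell a\,(-e_1+(t-1)f).
\]
This is \eqref{eq:beta} without the last sum.

While $p$ and $q$ are positive, blow up the next point $q_j$ and proceed as
follows.
\begin{itemize}
\item If $p\ge q$, apply (B) alone. This lowers $\lambda$ by $1$, replaces
$(p,q)$ by $(p-q,q)$, and subtracts $\ell q\epsilon_j$ from $b(u)$.
\item If $p<q$, apply (B) and then (M). The mutation is through
$\Lambda_1(-\epsilon_j)$, of degree $\lambda-1$, so it subtracts $\ell
p[\Lambda_1(-\epsilon_j)]$ from $\Phi(u)$. The first line bundle is again
$\Lambda_1$. Thus $(p,q)$ becomes $(p,q-p)$, and $\ell p\epsilon_j$ is
subtracted from $b(u)$.
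\end{itemize}
After $s$ steps we are on $Y$, and $b(u)=\beta(u)$. If $a>0$, we have reached
$(p,q)=(0,1)$, and we apply (M) once more, subtracting $\ell[\Lambda_1]$ from
$\Phi(u)$. Whether or not $a>0$, the functor $\Psi$ now takes $(r_0,d_0)$ to
$(0,-1)$, and $\Phi(u)$ has rank $0$ and first Chern class $-\beta(u)$. Shift
$\Phi$ and $\Psi$ by $1$, and twist everything by the inverse of the first
line bundle. This gives (b), since objects orthogonal to $\sO_Y$ have
$\chi=0$.

An autoequivalence of $D(E)$ takes stable sheaves to shifts of stable
sheaves, these being the simple objects. In each step above, a stable bundle
$L$ is replaced by a complex $H^0(L)\otimes\sO_E\to L$ or
$L\to\Hom(L,L')^*\otimes L'$ in degrees $0$ and $1$; the other $\Ext$ groups
vanish because of the slopes. Its rank and degree then determine the shift.
It is a bundle while $q>0$, and a point sheaf in degree $1$ at the end. Since
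$\Psi$ is an equivalence and takes no other class to that of a point, every
point sheaf arises in this way, and the first part of (a) follows by taking
extensions. The second part holds because spherical twists and twists by line
bundles fix such classes, and the two shifts cancel.

For (c), $T(\sO_x)$ is the ideal sheaf of $x$ in its fiber, and the moves do
not change it.
\end{proof}

We fix this presentation, and Poisson structures on $X$ and $Y$ vanishing on
$E$.

\begin{lem}\label{lem:poisson}
After rescaling the Poisson structure of $X$, the functor $\Phi$ respects the
Poisson structures on the moduli spaces of simple sheaves, at every $M$ for
which $M$ and $\Phi(M)$ are sheaves.
\end{lem}

\begin{proof}
Serre duality on $X$ and $Y$ gives a map, natural in $A$ and $M$,
\[
\Hom(A,M\otimes\omega_X)\cong\Hom(\Phi A,\Phi M\otimes\omega_Y)
\xrightarrow{\alpha_Y}\Hom(\Phi A,\Phi M)\cong\Hom(A,M).
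\]
By Yoneda's lemma it comes from a natural map $M\otimes\omega_X\to M$. On
sheaves, this is multiplication by a section $\alpha'$ of $\omega_X^{-1}$. It
is invertible for $M=\sO_x$ with $x\notin E$, since $P_x$ is disjoint from
$E$. So $\alpha'$ has divisor $E$. Taking $A=M[-1]$ identifies the two
Poisson bivectors.
\end{proof}

\section{Null sheaves}

\begin{defn}
A coherent sheaf $N$ on $Y$ is {\em null} if its support does not contain $E$
and $H^*(N\otimes\Lambda_j^{-1})=0$ for all $j$.
\end{defn}

A nonzero null sheaf has no sections, so it is pure of dimension $1$. The
image of a map of null sheaves is null: its twists have no $H^0$ because it
is a subsheaf, and no $H^1$ because it is a quotient. Null sheaves therefore
form an abelian category, closed under extensions.

\begin{lem}\label{lem:trunc}
If the support of $N\in\Phi D(X)$ does not contain $E$, then the cohomology
sheaves $\cH^i(N)$ are null, and $\cH^i(N)|_E\cong\cH^i(N|_E)$.
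\end{lem}

\begin{proof}
The sheaves $\cH^i(N)$ have dimension $\le1$, so the hypercohomology spectral
sequence of $N\otimes\Lambda_j^{-1}$ has two columns and degenerates. Its
limit is $0$, so these sheaves are null. Being pure and transverse to $E$,
they have no higher Tor with $\sO_E$.
\end{proof}

\begin{lem}\label{lem:points}
The null sheaves disjoint from $E$ are the objects $\Phi(Q)[-1]$, with $Q$ a
sheaf of finite length on $X\setminus E$. Their first Chern classes are
multiples of $f$.
\end{lem}

\begin{proof}
These objects are extensions of sheaves $P_x$, which have class $f$.
Conversely, such a null sheaf is $\Phi(Q)[-1]$ for a complex $Q$ with
$Q|_E=0$. As $E$ is ample on $X$, the support of $Q$ is finite. Then
$\cH^i(\Phi(Q)[-1])=\Phi(\cH^i(Q))[-1]$ for all $i$, so $Q$ is a sheaf.
\end{proof}

\begin{lem}\label{lem:heart}
{\rm(a)} If $M$ is a torsion-free sheaf on $X$ and $M|_E$ is a semistable
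bundle of slope $\mu$, then $\Phi(M)$ is a null sheaf.

{\rm(b)} Every null sheaf is $\Phi(M)$ for a complex $M$ with cohomology in
degrees $0$ and $1$. The sheaf $\cH^1(M)$ has finite length and is disjoint
from $E$. The sheaf $\cH^0(M)$ is torsion-free, and its restriction to $E$ is
zero or a semistable bundle of slope $\mu$.
\end{lem}

\begin{proof}
(a) The restriction $\Phi(M)|_E$ is a torsion sheaf. By
Lemmas~\ref{lem:trunc} and \ref{lem:points}, each $\cH^i(\Phi M)$ with
$i\ne0$ has the form $\Phi(Q_i)[-1]$. If the top cohomology were in a degree
$i>0$, we would get a nonzero map $M\to Q_i[-i-1]$. If the bottom cohomology
were in a degree $i<0$, we would get a nonzero map $Q_i\to M[i+1]$. Neither
exists for a torsion-free sheaf $M$.

(b) Write the null sheaf as $N=\Phi(M)$. Then $M|_E=\Psi^{-1}(N|_E)$ is zero
or a semistable bundle of slope $\mu$. So $M$ is a vector bundle near $E$,
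and hence outside a finite set. For $x\notin E$ we have
\begin{equation}\label{eq:fibers}
\Ext^i(M,\sO_x)\cong\Ext^{i+1}(N,P_x).
\end{equation}
So $M$ is locally a complex of free sheaves in degrees $-1,0,1$. Then
$\cH^{-1}(M)$ is a subsheaf of a free sheaf with finite support, and
vanishes. Finally $\Hom(\sO_x,\cH^0(M))=\Ext^{-1}(P_x,N)=0$, so $\cH^0(M)$ is
torsion-free.
\end{proof}

Call a null sheaf {\em irreducible} if it is nonzero and has no nonzero
proper null subsheaf.

\begin{thm}\label{thm:null}
The functor $\Phi$ is a bijection from the slope-stable bundles on $X$ whose
restriction to $E$ is semistable of slope $\mu$ to the irreducible null
sheaves that meet $E$.
\end{thm}

\begin{proof}
Let $M$ be such a bundle, and let $0\to\Phi M'\to\Phi M\to\Phi M''\to0$ be an
exact sequence of null sheaves. Then $\cH^1(M'')=0$, and
\[
0\to\cH^0(M')\to M\to\cH^0(M'')\to\cH^1(M')\to0
\]
is exact. If $\cH^0(M')\ne0$, it has slope $\mu$ and thus full rank, so
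$M''=0$. Otherwise the torsion-free sheaf $\cH^0(M'')$ contains the bundle
$M$ with quotient of finite length. The quotient must vanish, so $M'=0$.

Conversely, let $N=\Phi(M)$ be irreducible and meet $E$. There are no nonzero
maps between $N$ and $P_x$ in either direction, so by Serre duality
\eqref{eq:fibers} vanishes for $i\neq0$. Hence $M$ is a vector bundle. Let
$M'\subset M$ be a nonzero saturated subsheaf of smaller rank and slope
$\ge\mu$. Then $M'|_E\subset M|_E$, so both $M'|_E$ and $(M/M')|_E$ are
semistable bundles of slope $\mu$. By Lemma~\ref{lem:heart}(a), $\Phi(M')$ is
a nonzero proper null subsheaf of $N$, a contradiction.
\end{proof}

\section{Spectral curves}

Fix $v\in K_\mu$ of rank $r>0$, and a semistable bundle $F$ on $E$ with the
same rank and degree. Let $\cL^\circ(v,F)\subset\cL(v,F)$ be the open subset
of slope-stable vector bundles.

Let $L_\nu$ be the distinct stable factors of $F$. Each indecomposable
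summand of $F$ is an iterated self-extension of one $L_\nu$. Let $n_{\nu,i}$
be the number of summands built from at least $i$ copies of $L_\nu$. We have
$\Psi(L_\nu)=\sO_{x_\nu}$ for distinct points $x_\nu\in E$. Define
$\pi:\tY\to Y$ by blowing up the point $x_\nu$ of $E$ once for each $i$ with
$n_{\nu,i}>0$, and let $\eta_{\nu,i}$ be the total transforms of the
exceptional curves. The {\em spectral class} is
\begin{equation}\label{eq:tb}
\tb=\beta(v)-\sum_{\nu,i}n_{\nu,i}\eta_{\nu,i}.
\end{equation}
More generally, let $\Pi\subset\Pic(\tY)$ be the lattice of classes
$\gamma=\beta(u)-\sum m_{\nu,i}\eta_{\nu,i}$ with $u\in K_\mu$ and $\sum
m_{\nu,i}=\ell(u)$. Such a class determines $u$, by
Proposition~\ref{prop:transform}(b), and we put
\[
\det\gamma=\det(u|_E)\otimes\bigotimes_{\nu,i}\det(L_\nu)^{-m_{\nu,i}}\in\Pic^0(E).
\]
Neither $\Pi$ nor $\det$ depends on the auxiliary points $p_i$ and $q_j$.

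\begin{lem}\label{lem:general}
The lattice $\Pi$ consists of the classes orthogonal to $E$ and to all the
$\Lambda_j$, and $\gamma|_E\cong\det\gamma$ for $\gamma\in\Pi$. If the
auxiliary points are very general, every class with trivial restriction to
$E$ lies in $\Pi$.
\end{lem}

\begin{proof}
A class $(0,\gamma_0,0)\in K(Y)$ lies in $\Phi K(X)$ iff
$\gamma_0\cdot\Lambda_j=0$ for all $j$. If it equals $\Phi(u)$, then $u\in
K_\mu$ and $\ell(u)=\gamma_0\cdot E$, by Proposition~\ref{prop:transform}(a).
This gives the description of $\Pi$. For $\gamma\in\Pi$, the restriction
$\gamma|_E$ is the determinant of $\Psi([u|_E]-\sum m_{\nu,i}[L_\nu])$, and
$\Psi$ fixes this class.

Since $H^1(\sO_X)=0$, the auxiliary points range over a dense open subset of
the locus in $E^{k+s}$ where $\sum p_i\sim-K_X|_E$. Let $V\subset E^\perp$
consist of the classes $\sum a_ie_i+\sum b_j\epsilon_j$ with $\sum a_i+\sum
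b_j=0$. The restriction $\sum a_ip_i+\sum b_jq_j$ is constant on our locus
only if the $b_j$ vanish and the $a_i$ are equal, that is, only for the zero
class. So $V\cap\Pi=0$. Now $V$ has rank $k+s-1$, and $\Pi$ is cut out of
$E^\perp$ by $k+s-1$ equations, since $\Lambda_1$ is trivial. Hence
$V\oplus\Pi$ has finite index in $E^\perp$. It follows that the restriction
of each class in $E^\perp\setminus\Pi$ is nonconstant, and so is trivial only
on a proper closed subset.
\end{proof}

From now on the auxiliary points are very general. In particular, every curve
on $\tY$ disjoint from $E$ is orthogonal to the $\Lambda_j$.

We need some facts about the minimal lift $\pi^{*!}N=\im(\pi^*N\to\pi^!N)$ of
a pure $1$-dimensional sheaf $N$, all from \cite{R1}. It is pure
(Prop.~7.11), it satisfies $\dR\pi_*\pi^{*!}N\cong N$ (Prop.~4.6), and it can
be computed one blowup at a time (Prop.~4.7). It has no nonzero subsheaf or
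quotient killed by $\dR\pi_*$ (Prop.~5.6). Conversely, a pure sheaf is a
minimal lift if it has no nonzero map to or from $\sO_\Theta(-1)$ for any
exceptional component $\Theta$ (Thm.~5.15). The next lemma makes
\cite[Cor.~7.10]{R1} explicit.

\begin{lem}\label{lem:lift}
Let $N$ be a null sheaf with $c_1(N)=\beta(v)$. Then $N|_E\cong\Psi(F)$ iff
$\pi^{*!}N$ is disjoint from $E$ and has first Chern class $\tb$.
\end{lem}

\begin{proof}
Let $\pi_1$ be the blowup of one point $x\in E$, with exceptional curve
$\eta$. By \cite[Prop.~6.4]{R1} there is an exact sequence
\[
0\to\sO_\eta(-1)^n\to\pi_1^*N\to\pi_1^{*!}N\to0,\qquad n=\dim\Ext^1(\sO_x,N).
\]
As $N$ is pure of rank $0$, we have $n=\dim\Hom(N,\sO_x)$, which is the
number of cyclic summands of $N|_E$ at $x$. The sequence stays exact on
restriction to $E$. So the lift subtracts $n\eta$ from $c_1$, and it divides
$N|_E$ by its socle at $x$, shortening each of those summands by $1$. Now
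iterate.
\end{proof}

A sheaf of rank $0$ with $\chi=0$ is stable iff all its nonzero proper
subsheaves have $\chi<0$, whatever the polarization. Let $\cJ$ be the space
of stable sheaves on $\tY$ of class $(0,\tb,0)$ that are disjoint from $E$.
This is the generalized Hitchin system of $(\tY,\tb)$. It is symplectic of
dimension $\tb^2+2$, and the Fitting support maps it to $|\tb|$. Over a
smooth connected curve $\Gamma$ of genus $g$, the fiber is $\Pic^{g-1}(\Gamma)$
and is Lagrangian \cite{DM}. Let $\cJ^\circ\subset\cJ$ be the complement of
the theta divisors $H^0(\tN\otimes\Lambda_j^{-1})\ne0$, for $1\le j\le m$.

\begin{thm}\label{thm:hitchin}
The map $M\mapsto\pi^{*!}\Phi(M)$ is an isomorphism
$\cL^\circ(v,F)\cong\cJ^\circ$, and it respects the symplectic forms up to a
constant factor.
\end{thm}

\begin{proof}
Let $M\in\cL^\circ(v,F)$, $N=\Phi(M)$ and $\tN=\pi^{*!}N$. By
Lemma~\ref{lem:lift}, $\tN$ has class $(0,\tb,0)$ and is disjoint from $E$.
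The sheaves $\tN\otimes\Lambda_j^{-1}$ have no cohomology. If $\tN$ is not
stable, there is thus an exact sequence $0\to N'\to\tN\to N''\to0$ of nonzero
sheaves with $\chi(N')=0$. By Lemma~\ref{lem:general},
$\chi(N'\otimes\Lambda_j^{-1})=0$ for all $j$, so these twists of $N'$ and
$N''$ also have no cohomology. The Leray spectral sequence then shows that
$R^1\pi_*N'=R^1\pi_*N''=0$, and that $0\to\pi_*N'\to N\to\pi_*N''\to0$ is an
exact sequence of null sheaves. But $N$ is irreducible, so $\dR\pi_*$ kills
$N'$ or $N''$. This is impossible for a minimal lift. Hence
$\tN\in\cJ^\circ$.

Conversely, let $\tN\in\cJ^\circ$. The sheaves $\sO_\Theta(-1)$, for $\Theta$
exceptional, are stable with $\chi=0$. They differ from $\tN$, since
$\tb\cdot f>0$. So $\tN$ is the minimal lift of the null sheaf $N=\pi_*\tN$,
and $N|_E\cong\Psi(F)$ by Lemma~\ref{lem:lift}. Let $N'\subset N$ be a
nonzero null subsheaf. Then $\pi^*N'$ has no cohomology
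\cite[Lemma~4.1]{R1}, so its image in $\tN$, which is nonzero, has
$\chi\ge0$. By stability the image is $\tN$. The null sheaf $N/N'$ thus has
finite support, and vanishes. By Theorem~\ref{thm:null}, $N=\Phi(M)$ for a
unique $M\in\cL^\circ(v,F)$.

Our map is therefore a bijection. Since $\Phi$ is a fully faithful
Fourier--Mukai functor whose image is defined by an open condition, it
identifies a neighborhood of $M$ in the moduli space of simple sheaves with a
neighborhood of $N$. This is Poisson by Lemma~\ref{lem:poisson}. The minimal
lift is in turn a symplectomorphism from the leaf of $N$ onto an open subset
\cite[Thm.~7.8, Cor.~7.10]{R1}.
\end{proof}

To decide when $\cJ$ is nonempty, we use a theorem of Harbourne
\cite[Thm.~III.1(c),(d)]{H2}. Combined with Bertini's theorem, it says that
if $\gamma\neq0$ is a nef class on $\tY$ with $\gamma|_E$ trivial, then the
general member of $|\gamma|$ is disjoint from $E$, and one of the following
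holds.
\begin{itemize}
\item[(i)] The general member is smooth and connected.
\item[(ii)] $\gamma=e\delta$ with $e\ge2$, where $|\delta|$ is a
base-point-free pencil of genus one curves.
\item[(iii)] $\gamma=\Theta+e\delta$ with $e$ and $\delta$ as in (ii), where
the fixed part $\Theta$ is a $-2$-curve with $\Theta\cdot\delta=1$.
\end{itemize}
In the last two cases, the moving part of every member is a sum of $e$ curves
of the pencil.

\begin{prop}\label{prop:exist}
The following are equivalent: {\rm(1)} $\cL^\circ(v,F)\ne\emptyset$; {\rm(2)}
$\cJ\ne\emptyset$; {\rm(3)} $|\tb|$ contains an integral curve disjoint from
$E$. When they hold, the general member of $|\tb|$ is smooth.
\end{prop}

\begin{proof}
Given a curve as in (3), take a general line bundle with $\chi=0$ on its
normalization. Each $\Lambda_j$ has degree $0$ on the curve, so the direct
image lies in $\cJ^\circ$. Thus (3) implies (1), and (1) implies (2), by
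Theorem~\ref{thm:hitchin}.

Now let $\tN\in\cJ$. Its Fitting support lies in $|\tb|$ and is disjoint from
$E$. Suppose that $\tb\cdot\Theta<0$ for an integral curve $\Theta$. Then
$\Theta$ is a component of the support, and is a $-2$-curve by adjunction.
Since $\chi(\sO_\Theta(-1),\tN)=-\tb\cdot\Theta>0$, Serre duality gives a
nonzero map between these stable sheaves in one direction or the other. So
$\tb=\Theta$, and we are done. Otherwise $\tb$ is nef, and we must exclude
(ii) and (iii).

In case (ii), the line bundles of degree $0$ on the general curves of
$|\delta|$ lie in a $2$-dimensional leaf on $\tY$, with zero restriction to
$E$. Apply the proof of Theorem~\ref{thm:conn} to this leaf. Here $G=0$, so
\eqref{eq:cn} shows that $\ch(B_M)\ne0$. Form $B_{\tN}$ in the same way. The
sheaf $\tN$ is stable, and its class is $e$ times that of the semistable
sheaf $\cM_z$, so there are no nonzero maps between them in either direction.
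As $\tN\otimes\omega_{\tY}\cong\tN$ and $\chi(\tN,\cM_z)=0$, we get
$B_{\tN}=0$. This contradicts $\ch(B_{\tN})=e\ch(B_M)$.

In case (iii), let $A$ and $N'$ be the largest subsheaves of $\tN$ supported
on $\Theta$ and on curves of the pencil, respectively, and let $N''=\tN/A$.
Then $N'\subset N''$, and $N''/N'$ is a quotient of $\tN/N'$, which is a line
bundle on $\Theta$. Choose a curve of the pencil in the support, with local
coordinate $z$ on the base, and let $N'_0\subset N''_0$ be the summands
supported on it. Since $\Theta$ is a section, $N''_0/N'_0\cong\C[z]/z^l$ for
some $l\geq0$. The kernel of $z$ on $N'_0$ is a nonzero proper subsheaf of
$\tN$, so it has $\chi\le-1$. The kernel of $z$ on $N''_0$ therefore has
$\chi\le0$. But it has the same Euler characteristic as $N''_0/zN''_0$, a
nonzero proper quotient of $\tN$, for which $\chi\ge1$.
\end{proof}

Together with Theorem~\ref{thm:conn}, this gives the following.

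\begin{cor}
If the leaf $\cL(v,F)$ contains a slope-stable vector bundle, then it is
birational, compatibly with the symplectic forms up to scale, to the relative
$\Pic^{g-1}$ of the smooth curves in $|\tb|$. In particular, it is birational
to an algebraically completely integrable system of genus $g=1+\tb^2/2$.
\end{cor}

\section{The Deligne--Simpson problem}

A {\em marking} of $\tY$ is the basis $h,b_1,\dots,b_n$ of $\Pic(\tY)$ given
by a sequence of blowdowns to $\P^2$; the centers of the blowups all lie on
$E$. The classes
\[
\sigma_0=h-b_1-b_2-b_3,\qquad\sigma_i=b_i-b_{i+1}\quad(1\le i<n)
\]
are the simple roots of a Kac--Moody root system of type $\mathsf E_n$ in
$E^\perp$, for minus the intersection form. The real roots are the Weyl
translates of the simple roots. The positive imaginary roots are the Weyl
translates of the nonzero nonnegative combinations $\gamma$ of simple roots
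that have connected support and satisfy $\gamma\cdot\sigma_i\ge0$ for all $i$
\cite[Thm.~5.4]{Ka}. The simple reflections are transpositions and a
quadratic Cremona transformation.

We use the following classical alternative (see \cite{H1,R2}). If
$\sigma_i|_E$ is trivial, then $\sigma_i$ is the class of a $-2$-curve
disjoint from $E$: two consecutive centers coincide on $E$, or the first
three are collinear. Otherwise, reflection in $\sigma_i$ takes the marking to
another marking.

Fix a marking of $S$ and extend it by the $\epsilon_j$ and the
$\eta_{\nu,i}$. Define
\[
R=\{\gamma\in\Pi:\ \gamma\text{ is a positive root and }\det\gamma\cong\sO_E\},
\qquad g(\gamma)=1+\gamma^2/2.
\]
By Lemma~\ref{lem:general}, $R$ is the set of positive roots with trivial
restriction to $E$.

\begin{lem}\label{lem:roots}
Every element of $R$ is the class of an effective divisor disjoint from $E$.
The class of every integral curve disjoint from $E$ lies in $R$.
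\end{lem}

\begin{proof}
We prove the first claim for all markings at once, by induction on the height
of the root $\gamma$. It holds for simple roots. Suppose that $\gamma$ is not
simple and that $\gamma\cdot\sigma_i<0$ for some $i$. Then
$\gamma'=\gamma+(\gamma\cdot\sigma_i)\sigma_i$ is a positive root of smaller
height. If $\sigma_i|_E$ is trivial, apply the claim to $\gamma'$ and add a
multiple of the curve $\sigma_i$. If not, reflect the marking; this lowers
the height of $\gamma$.

There remains the case that $\gamma=eh-\sum m_ib_i$ meets all simple roots
nonnegatively. Since $m_n$ is the coefficient of $\sigma_{n-1}$, this gives
\begin{equation}\label{eq:standard}
e\ge m_1+m_2+m_3,\qquad m_1\ge\dots\ge m_n\ge0.
\end{equation}
Then $\gamma$ is a nonnegative combination of the nef classes $h$, $h-b_1$,
$2h-b_1-b_2$ and the divisors $E+b_{j+1}+\dots+b_n$ with $j\geq3$. The
components of the latter have classes $E$, $b_i$ and $b_i-b_{i'}$ with
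$i<i'$, and $\gamma$ is nonnegative on all of these. So $\gamma$ is nef, and
Harbourne's theorem applies.

Now let $\Gamma$ be an integral curve disjoint from $E$. Suppose that
$\Gamma\cdot\sigma_i<0$. If $\sigma_i|_E$ is trivial, then $\Gamma=\sigma_i$
is a root. Otherwise we reflect the marking and repeat. This terminates,
because each step either sorts the $m_i$ or lowers $e=\Gamma\cdot h\ge0$. If
it does not end at a simple root, then \eqref{eq:standard} holds, since $b_n$
is a $-1$-curve different from $\Gamma$. The coefficients of
$\sigma_0,\sigma_1,\sigma_2,\dots$ in $\Gamma$ are then $e$, $e-m_1$,
$2e-m_1-m_2$, and $m_{i+1}+\dots+m_n$ for $i\ge3$. They are nonnegative with
connected support, so $\Gamma$ is a root. It is positive for the original
marking, as otherwise $-\Gamma$ would be effective by the first claim.
\end{proof}

\begin{thm}\label{thm:dsp}
Let $X$ be a del Pezzo surface with smooth anticanonical curve $E$, let $v$
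be a class of positive rank, and let $F$ be a semistable bundle on $E$ with
the same rank and degree. Define $\tb$ by \eqref{eq:beta} and \eqref{eq:tb}.
Then $F$ extends to a slope-stable bundle of class $v$ on $X$ iff $\tb\in R$
and
\[
g(\tb)>g(\gamma_1)+\dots+g(\gamma_l)
\]
whenever $\tb=\gamma_1+\dots+\gamma_l$ with $l\ge2$ and all $\gamma_i\in R$.
In that case these bundles form a smooth irreducible symplectic variety of
dimension $2g(\tb)$.
\end{thm}

\begin{proof}
Let $\Gamma\ne0$ be an effective divisor disjoint from $E$. Then
$h^2(\Gamma)=0$, and Serre duality gives
$h^1(\Gamma)=h^1(-\Gamma-E)=h^0(\sO_\Gamma)$. By Riemann--Roch,
\[
\dim|\Gamma|=g(\Gamma)+h^0(\sO_\Gamma)-1\ge g(\Gamma),
\]
with equality if $\Gamma$ is integral.

By Proposition~\ref{prop:exist}, we must decide whether $|\tb|$ has an
integral member disjoint from $E$. If it does, then $\tb\in R$ by
Lemma~\ref{lem:roots}, and $\dim|\tb|=g(\tb)$. For a decomposition in $R$,
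the addition map $\prod|\gamma_i|\to|\tb|$ is finite and not surjective, and
$\dim|\gamma_i|\ge g(\gamma_i)$. This gives the inequality.

Conversely, suppose that $\tb\in R$ but that there is no such member. The
members disjoint from $E$ form a nonempty open set, of dimension at least
$g(\tb)$. It is covered by the images of finitely many products
$\prod|\Gamma_i|$, each with at least two factors, where the $\Gamma_i$ are
integral and disjoint from $E$. For one of these, $g(\tb)\le\sum
g(\Gamma_i)$, and the $\Gamma_i$ lie in $R$.

The last claim follows from Theorems~\ref{thm:conn} and \ref{thm:hitchin}.
\end{proof}

\begin{cor}\label{cor:generic}
Suppose that $r\ge2$, that $\det F\cong c_1(v)|_E$, and that no nonzero
proper subsheaf of $F$ of slope $\mu$ has determinant restricted from $X$.
Then $F$ extends to a slope-stable bundle of class $v$ iff $\tb$ is a root.
\end{cor}

\begin{proof}
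Suppose that $\tb$ is a root. It is positive, because $\tb\cdot f>0$ and $f$
is nonnegative on the simple roots. So $\tb\in R$, and we may choose a member
$\sum\Gamma_i$ of $|\tb|$ disjoint from $E$, with the $\Gamma_i$ integral and
possibly repeated. The integers
$\ell_{i,\nu}=\Gamma_i\cdot\sum_j\eta_{\nu,j}$ are nonnegative, and their sum
over $i$ is the multiplicity of $L_\nu$ in $F$. Since $\det\Gamma_i$ is
trivial, $\bigotimes_\nu\det(L_\nu)^{\ell_{i,\nu}}$ is restricted from $X$.
By hypothesis, the $\ell_{i,\nu}$ therefore vanish for all but one $i$, say
$i=1$. Every other component is either $\pi$-exceptional or a curve on $Y$
disjoint from $E$. In the latter case it supports a null sheaf of rank $1$,
so its class is a multiple of $f$ by Lemma~\ref{lem:points}. Thus $\tb$ is
nonnegative on each component of $Z=\sum_{i>1}\Gamma_i$, because
$n_{\nu,j}\ge n_{\nu,j+1}$, and $\Gamma_1\cdot f=r$.

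If $\tb\cdot\Gamma_1<0$, then $\Gamma_1^2=-2$ and $Z\cdot\Gamma_1\le1$. As
$r\ge2$, the divisor $Z$ is then $\pi$-exceptional, and $0\le\tb\cdot
Z\le1+Z^2$ forces $Z=0$. Otherwise $\tb$ is nef. In Harbourne's cases (ii)
and (iii), the previous paragraph applied to a general member shows that
$\delta$ is a multiple of $f$, so that $r=\tb\cdot f\le1$. Thus in every case
there is an integral member, and Proposition~\ref{prop:exist} applies. The
converse is part of Theorem~\ref{thm:dsp}.
\end{proof}

\begin{cor}\label{cor:dlp}
A class $v$ of rank $r\ge2$ on a del Pezzo surface is the class of a
slope-stable bundle iff $\beta(v)-\eta_1-\dots-\eta_\ell$ is a root. Here
$\ell=\gcd(r,d)$, and the $\eta_i$ are $\ell$ further exceptional classes.
\end{cor}

\begin{proof}
A very general bundle $F$ on $E$ with the given rank and determinant is a sum
of $\ell$ distinct stable bundles of slope $\mu$, and it satisfies the
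hypothesis of Corollary~\ref{cor:generic}. It remains to see that any
slope-stable bundle $M$ deforms to one with such a restriction. We have
$\Ext^2(M,M)=0$, and the traceless part of $\Ext^2(M,M\otimes\omega_X)$
vanishes. So restriction is a smooth map from deformations of $M$ to
deformations of $M|_E$ with fixed determinant. The stack of bundles on $E$
with fixed rank and determinant is irreducible, and the claim follows.
\end{proof}

\begin{rem}
Here are some examples on $\P^2$. For $v=(5,2h,6)$ the class in
Corollary~\ref{cor:dlp} is $2h-e_1-\epsilon_1-\dots-\epsilon_4-\eta_1$, a
conic through six points. It corresponds to the exceptional bundle of rank
$5$. The class $v=(10,3h,10)$ also has $\chi(v,v)=1$, but it gives
$3h+e_1-\epsilon_1-\dots-\epsilon_9-\eta_1$, which is not a root, in
agreement with \cite{DLP}. For a nongeneric case, take $r=2$, $c_1=0$,
$c_2=2$ and $F=L\oplus L$ with $L^2\cong\sO_E$. Then $\tb=2(e_1+f-\eta)$, and
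Theorem~\ref{thm:dsp} shows that $F$ extends iff $L$ is nontrivial. The
spectral curves then form a Halphen pencil of index $2$.
\end{rem}

\section{Rigid bundles}

Following \cite[\S8]{R1}, a sheaf is {\em rigid} if it is isomorphic to every
sheaf of homological dimension $\le1$ with the same Chern character and the
same restriction to $E$.

\begin{thm}\label{thm:rigid}
For $M\in\cL^\circ(v,F)$, the following are equivalent.
\begin{itemize}
\item[{\rm(1)}] $M$ is rigid.
\item[{\rm(2)}] $\tb$ is a real root.
\item[{\rm(3)}] $\Phi(M)\cong\pi_*\sO_\Theta(-1)$ for a $-2$-curve $\Theta$
on $\tY$ disjoint from $E$.
\end{itemize}
Conversely, if $\tb$ is the class of a $-2$-curve, then $F$ has a unique
torsion-free extension of class $v$, and it is a rigid slope-stable bundle.
\end{thm}

\begin{proof}
The leaf of $M$ has dimension $\tb^2+2$ and $\tb$ is a root, so (1) implies
(2). If $\tb^2=-2$, then by Proposition~\ref{prop:exist} the class $\tb$ is
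that of a $-2$-curve $\Theta$. The only stable sheaf of class $(0,\Theta,0)$
is $\sO_\Theta(-1)$, and this gives (3).

Assume (3). Then $\sO_\Theta(-1)$ is the minimal lift of $\Phi(M)$
\cite[Prop.~4.8]{R1}, so the leaf has dimension $0$. Let $M'$ be another
sheaf of homological dimension $\le1$ with class $v$ and restriction $F$. It
is locally free near $E$, hence torsion-free, and it is slope-semistable
because $F$ is semistable. By \cite[Prop.~8.1]{R1}, the integer
\[
\dim\Hom(M,M')-\dim\im\bigl(\Ext^1(M,M'\otimes\omega_X)\to\Ext^1(M,M')\bigr)
+\dim\Hom(M',M)
\]
has the same value as for $M'=M$, namely $2$. So there is a nonzero map in
one direction. It has full rank, since $M$ is slope-stable, and it is then an
isomorphism by comparison of Chern characters. This proves (1).

For the last claim, a $-2$-curve of class $\tb$ is disjoint from $E$ by
adjunction, so Proposition~\ref{prop:exist} provides $M$, and $M$ satisfies
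(2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah, Vector bundles over an elliptic curve, {\em Proc.
London Math. Soc.} 7 (1957).

\bibitem{Bo} F. Bottacin, Poisson structures on moduli spaces of sheaves over
Poisson surfaces, {\em Invent. Math.} 121 (1995).

\bibitem{Bou} P. Bousseau, Scattering diagrams, stability conditions, and
coherent sheaves on $\P^2$, arXiv:1909.02985.

\bibitem{BBG} P. Bousseau, T. Bridgeland and L. Giovenzana, Boomerangs,
elliptic curves and del Pezzo surfaces, arXiv:2612.33046.

\bibitem{BK} I. Burban and B. Kreussler, Derived categories of irreducible
projective curves of arithmetic genus one, {\em Compos. Math.} 142 (2006).

\bibitem{CB} W. Crawley-Boevey, On matrices in prescribed conjugacy classes
with no common invariant subspace and sum zero, {\em Duke Math. J.} 118
(2003).

\bibitem{DM} R. Donagi and E. Markman, Spectral curves, algebraically
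completely integrable Hamiltonian systems, and moduli of bundles,
arXiv:alg-geom/9507017.

\bibitem{DLP} J.-M. Dr\'ezet and J. Le Potier, Fibr\'es stables et fibr\'es
exceptionnels sur $\P_2$, {\em Ann. Sci. \'Ecole Norm. Sup.} 18 (1985).

\bibitem{FMW} R. Friedman, J. Morgan and E. Witten, Vector bundles over
elliptic fibrations, {\em J. Algebraic Geom.} 8 (1999).

\bibitem{H1} B. Harbourne, Complete linear systems on rational surfaces, {\em
Trans. Amer. Math. Soc.} 289 (1985).

\bibitem{H2} B. Harbourne, Anticanonical rational surfaces, {\em Trans. Amer.
Math. Soc.} 349 (1997).

\bibitem{HLS} D. Hern\'andez Ruip\'erez, A. C. L\'opez Mart\'in and F. Sancho
de Salas, Relative integral functors for singular fibrations and singular
partners, {\em J. Eur. Math. Soc.} 11 (2009).

\bibitem{HP} L. Hille and M. Perling, Exceptional sequences of invertible
sheaves on rational surfaces, {\em Compos. Math.} 147 (2011).

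\bibitem{HM} J. C. Hurtubise and E. Markman, Surfaces and the Sklyanin
bracket, {\em Comm. Math. Phys.} 230 (2002).

\bibitem{Ka} V. G. Kac, {\em Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge Univ. Press, 1990.

\bibitem{KLS} D. Kaledin, M. Lehn and C. Sorger, Singular symplectic moduli
spaces, {\em Invent. Math.} 164 (2006).

\bibitem{Ki} F. Kirwan, Partial desingularisations of quotients of
nonsingular varieties and their Betti numbers, {\em Ann. of Math.} 122
(1985).

\bibitem{LMB} G. Laumon and L. Moret-Bailly, {\em Champs alg\'ebriques},
Springer, 2000.

\bibitem{LL} J. C. Lee and S. Lee, Symplectic leaves of meromorphic Hitchin
systems, arXiv:2606.31123.

\bibitem{LZ} D. Levine and S. Zhang, Brill--Noether and existence of
semistable sheaves on del Pezzo surfaces, arXiv:1910.14060.

\bibitem{Ma} E. Markman, Generators of the cohomology ring of moduli spaces
of sheaves on symplectic surfaces, {\em J. Reine Angew. Math.} 544 (2002).

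\bibitem{MPS} M. Matviichuk, B. Pym and T. Schedler, Holonomic Poisson
geometry of Hilbert schemes, arXiv:2212.14763.

\bibitem{MS} D. McDuff and F. Schlenk, The embedding capacity of
4-dimensional symplectic ellipsoids, {\em Ann. of Math.} 175 (2012).

\bibitem{MSi} D. McDuff and K. Siegel, Sesquicuspidal curves, scattering
diagrams, and symplectic nonsqueezing, arXiv:2412.00561.

\bibitem{MN} K. McGerty and T. Nevins, The pure cohomology of multiplicative
quiver varieties, {\em Selecta Math.} 27 (2021).

\bibitem{Mu} S. Mukai, On the moduli space of bundles on K3 surfaces I, in
{\em Vector bundles on algebraic varieties (Bombay, 1984)}, Tata Inst., 1987.

\bibitem{Or} D. Orlov, Projective bundles, monoidal transformations, and
derived categories of coherent sheaves, {\em Russian Acad. Sci. Izv. Math.}
41 (1993).

\bibitem{R1} E. M. Rains, Birational morphisms and Poisson moduli spaces,
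arXiv:1307.4032 (version of July 2019).

\bibitem{R2} E. M. Rains, Generalized Hitchin systems on rational surfaces,
arXiv:1307.4033.

\bibitem{R3} E. M. Rains, The birational geometry of noncommutative surfaces,
arXiv:1907.11301.

\bibitem{Ru} A. N. Rudakov, Versal families and the existence of stable
sheaves on a del Pezzo surface, {\em J. Math. Sci. Univ. Tokyo} 3 (1996).

\bibitem{ST} P. Seidel and R. Thomas, Braid group actions on derived
categories of coherent sheaves, {\em Duke Math. J.} 108 (2001).

\bibitem{Ty} A. N. Tyurin, Symplectic structures on the moduli spaces of
vector bundles on algebraic surfaces with $p_g>0$, {\em Izv. Akad. Nauk SSSR
Ser. Mat.} 52 (1988).

\end{thebibliography}

\end{document}
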